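\documentclass[twoside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=magenta,linkcolor=black]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cL}{\mathscr L}
\newcommand{\cN}{\mathscr N}
\newcommand{\cO}{\mathscr O}
\newcommand{\cT}{\mathscr T}
\newcommand{\cV}{\mathscr V}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\GG}{\mathbf G}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
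\newcommand{\ZZ}{\mathbf Z}
\newcommand{\isom}{\simeq}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}

\title{Smooth images of toric fibrations over abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth complex projective variety which is the image of a toric fibration over an abelian variety becomes such a fibration on a finite \'etale cover. Achinger, Witaszek and Zdanowicz proposed this statement as a common generalization of the Occhetta--Wi\'sniewski conjecture and of the theorem of Demailly--Hwang--Peternell. They also pointed out that their method does not reach it, even if one grants their conjecture on Frobenius liftings and the ordinary reduction conjecture. Our proof is unconditional. It constructs torus actions on the target from the Newton polytope of the Jacobian of the given map. We also show that the statement fails in characteristic $p$ for maps which lift modulo $p^2$. The same example gives a negative answer to a question of Terentiuk on liftings of powers of Frobenius.
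\end{abstract}

\maketitle

\section{Introduction}

\subsection{Smooth images}

Smoothness of the target of a surjective morphism is often a severe constraint. Lazarsfeld \cite{Laz84}, answering a question of Remmert and Van de Ven, showed that a smooth image of $\PP^n$ is $\PP^n$ or a point. Two extensions of this result have been studied at length. For abelian varieties, the work of Debarre \cite{Deb89} and Hwang--Mok \cite{HM01} was completed by Demailly, Hwang and Peternell \cite{DHP08}: up to a finite \'etale cover, a smooth image is the product of an abelian variety with projective spaces. For complete toric varieties, Occhetta and Wi\'sniewski \cite{OW02} conjectured that a smooth image is toric, and proved this in Picard rank one.

Abelian and toric varieties are the two extreme cases of \emph{toric fibrations over abelian varieties}. These are the fiberwise toric compactifications of torus torsors over abelian varieties (see \S\ref{ss:models}). Achinger, Witaszek and Zdanowicz \cite{AWZ} conjectured that in characteristic $p$ such fibrations account for all smooth projective varieties whose Frobenius lifts modulo $p^2$, and they deduced the Occhetta--Wi\'sniewski conjecture from this. It led them \cite[Remark~4.4.2]{AWZ} to the following question in characteristic zero.

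\medskip
\begin{center}
\emph{Up to \'etale covers, are toric fibrations over abelian varieties closed under smooth images?}
\end{center}
\medskip

They explain why their reduction modulo $p$ does not apply to it. One would need primes at which the abelian variety is ordinary and at which, in addition, its reduction modulo $p^2$ is the Serre--Tate canonical lifting. Such primes are not known to exist in general, even for elliptic curves. They state a conditional result for quotients by finite groups.

\subsection{Main results}

We answer the question affirmatively.

\begin{thmi}[see Theorem~\ref{thm:main}] \label{thmi:main}
Let $Y$ be a proper toric fibration over a complex abelian variety, and let $f\colon Y\to X$ be a surjective morphism onto a smooth projective variety. Then some finite \'etale cover of $X$ is a toric fibration over an abelian variety.
\end{thmi}

Nothing is assumed about the dimension, the Picard rank or the Galois group. The torsor underlying $Y$ is arbitrary, so $Y$ need not have a dense orbit under any group. If $Y$ is toric, then $X$ is simply connected, and we obtain the Occhetta--Wi\'sniewski conjecture. If $Y$ is abelian, the proof recovers the projective case of \cite{DHP08} (Remark~\ref{rmk:dhp}).

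The general case does not split into these two, because $f$ can mix the base with the fibers. For example, let $L$ be an ample line bundle on an abelian variety of dimension $n-1\geq 1$. Then $Y=\PP(\cO\oplus L)$ surjects onto $\PP^n$, although no toric or abelian subvariety of $Y$ does.

In characteristic $p$ the theorem is false, even for maps that lift modulo $p^2$.

\begin{thmi}[see Theorem~\ref{thm:charp}] \label{thmi:charp}
For every prime $p$ there is a smooth projective surface $X$ over $\FF_p$ which lifts to $\ZZ/p^2$ together with $F_X^4$ and with a finite surjection from $E\times\PP^1$, where $E$ is an elliptic curve, but such that no finite \'etale cover of $X$ is a toric fibration over its Albanese variety.
\end{thmi}

Terentiuk \cite[Question~5.44]{Ter26} asked whether the conclusion of the conjecture of \cite{AWZ} holds as soon as some power of Frobenius lifts. Theorem~\ref{thmi:charp} shows that it does not. We make no claim about the conjecture of \cite{AWZ} itself.

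\subsection{Relation to other work}

Smooth images of toric varieties satisfy Bott vanishing \cite{AWZ}. This leads to classification results for special targets; see \cite{KT}. Kawakami, Sarkar and Witaszek \cite{KSW} treat images of toric pairs in Picard rank one, and Z.~Liu \cite{Liu26} studies Fano orbifolds covered by abelian varieties. On the dynamical side, Jiang and Luo \cite{JL26} reach the conclusion of Theorem~\ref{thmi:main} for manifolds with a Galois int-amplified endomorphism. The totally toric valuations introduced below are analogues of the totally invariant subvarieties of an endomorphism, which were recently described on $\PP^n$ in \cite{LM26,MY26}. We do not use the results of these six papers.

\subsection{Methods}

We may take $f$ generically finite. Call a valuation of $\CC(X)$ \emph{totally toric} if all its extensions to $\CC(Y)$ are toric. The main new result is Theorem~\ref{thm:enlarge}: after passing to an \'etale cover and changing $f$, all totally toric valuations come from a torus acting on $X$. To produce the action, we truncate the Jacobian $s$ of $f$ to a face of its Newton polytope, obtaining a section $s'$. We then take the trace of $(s'/s)\,\partial$, where $\partial$ is a toric vector field. For a face selected by a convexity argument, this trace generates a $\GG_m$-action on $X$, and $f$ degenerates to an equivariant map.

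The quotient of $X$ by the resulting torus has no totally toric valuations. It is therefore a klt Calabi--Yau pair on which every pseudo-effective divisor is nef. By induction and a splitting theorem of Ambro, we are reduced to the case in which $X$ is Fano and the torus is trivial.

Frobenius liftings enter only at this last step. On $Y$, the obstruction to lifting Frobenius need not vanish, but it always dies on a finite cover. This suffices because the reductions of a Fano manifold are globally $F$-regular, and it is how we avoid ordinarity. We then apply the invariant forms of \cite[\S 6]{AWZ} to rational curves. The final analysis of minimal rational curves is modeled on \cite{HM01}.

\subsection{Outline of the paper}

Section~\ref{s:prelim} collects facts on torus bundles. Section~\ref{s:val} studies totally toric valuations and constructs torus actions. Section~\ref{s:fano} treats the Fano case. Theorems~\ref{thmi:main} and~\ref{thmi:charp} are proved in Sections~\ref{s:proof} and~\ref{s:charp}.

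\subsection{Notation and conventions}

We work over $\CC$ unless we say otherwise. \'Etale covers are finite and connected. We write $q(X)$ for the irregularity of $X$, and $\tilde q(X)$ for its supremum over all \'etale covers. A \emph{valuation} is a non-negative rational multiple of a divisorial valuation, and $a(v;X,\Delta)$ denotes the log discrepancy.

A vector bundle on a projective variety is \emph{unipotent} if it is an iterated extension of trivial bundles. A map between unipotent bundles has constant rank, and its kernel, image and cokernel are unipotent. A unipotent subbundle of a trivial bundle is constant.

\section{Preliminaries} \label{s:prelim}

\subsection{Torus bundles and their models} \label{ss:models}

Let $A$ be an abelian variety, and let $T$ be a torus with character lattice $M$ and cocharacter lattice $N$. For a subtorus $S\subseteq T$, let $N_S\subseteq N_\QQ$ be the span of its cocharacters. A \emph{torus bundle} is a $T$-torsor
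\[
  P=\Spec_A\bigoplus_{m\in M}L_m .
\]
A \emph{toric model} of $P$ is a variety $Y=P\times^T X(\Sigma)$, where $X(\Sigma)$ is a smooth projective toric variety. We write $\pi\colon Y\to A$ for the projection, $D=Y\setminus P=\sum D_i$ for the boundary, and $u_i\in N$ for the primitive vector of $D_i$.

Every proper toric fibration over an abelian variety, in the sense of \cite[\S 2.1]{AWZ}, is the image of a toric model: split the torus by an isogeny and refine the fan. An \'etale cover of a toric model is pulled back from $A$, so it is again a toric model. The bundle $T_Y(-\log D)$ is an extension of $\Lie(A)\otimes\cO_Y$ by $\Lie(T)\otimes\cO_Y$. In particular $\omega_Y(D)$ has a nowhere vanishing section, which we denote by $\Omega$.

Every line bundle on $Y$ has the form $\cL=\pi^*\cL_0\otimes\cO_Y(\sum a_iD_i)$, and
\begin{equation} \label{eq:sections}
  H^0(Y,\cL^k)=\bigoplus_{m\in k\Pi\cap M}H^0(A,\cL_0^k\otimes L_m),
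  \qquad \Pi=\{m\in M_\RR \mid \pair{m}{u_i}\geq -a_i\}.
\end{equation}
For a section $\sigma=\sum\sigma_m$, let $\wt(\sigma)=\{m\mid\sigma_m\neq0\}$, and let $\Newt(\sigma)$ be the convex hull of $\wt(\sigma)$.

\begin{remark} \label{rmk:subpolytope}
Suppose that $\cL$ is semiample. Restricting to the $T$-fixed sections of $\pi$ shows that $\cL_0\otimes L_m$ is semiample at the vertices of $\Pi$. Hence it is a semiample $\QQ$-line bundle at every rational point of $\Pi$. Let $\Pi'\subseteq\Pi$ be a rational polytope, and let $R(\Pi')$ be the ring spanned by the summands of \eqref{eq:sections} with $m\in k\Pi'$. Then a Veronese subring of $R(\Pi')$ is the section ring of a semiample line bundle on a toric model of $P$. If $\Pi'$ is parallel to $N_S^\perp$, one can use a toric model of $P/S$ instead. In both cases this model surjects onto $\Proj R(\Pi')$.
\end{remark}

Each $w\in N_\QQ$ defines a \emph{toric valuation} of $\CC(P)$. It is trivial on $\CC(A)$, and on a sum of $T$-semi-invariant functions it is given by $w(\sum g_m)=\min\{\pair mw\mid g_m\neq0\}$. The toric valuations are exactly those with $a(w;Y,D)=0$. For $\sigma\in H^0(Y,\cL^k)$ we have
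\begin{equation} \label{eq:order}
  w(\sigma)=\min_{m\in\wt(\sigma)}\pair mw+k\,w\Bigl(\sum a_iD_i\Bigr).
\end{equation}

\begin{lemma} \label{lem:invariant}
An $S$-invariant valuation of $\CC(P)$ whose restriction to $\CC(P/S)$ is toric is itself toric.
\end{lemma}

\begin{proof}
On a sum of $S$-semi-invariants of distinct weights, an $S$-invariant valuation takes the minimum of the values of the terms. A sum of $T$-semi-invariants of a single $S$-weight is a $T$-semi-invariant times a sum of $T/S$-semi-invariants. So the valuation is given by the formula above.
\end{proof}

\subsection{Morphisms from toric models} \label{ss:quot}

Let $T_0\subseteq T$ be a subtorus and $A_0\subseteq A$ an abelian subvariety. Suppose that $L_m$ descends to $A/A_0$ for all $m$ in a finite index sublattice $\bar M$ of $M\cap N_{T_0}^\perp$. We then get a torus bundle $\bar P\to A/A_0$ with character lattice $\bar M$, and a smooth surjection $P\to\bar P$, which we call a \emph{quotient map}. The connected components of its fibers are $T_0$-torsors over abelian varieties.

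The relative tangent bundle of a quotient map extends to a subbundle of $T_Y(-\log D)$, which is an extension of $\Lie(A_0)\otimes\cO_Y$ by $\Lie(T_0)\otimes\cO_Y$. We call such subbundles \emph{standard}. They are unipotent, so two standard subbundles with the same fiber at one point of $Y$ are equal.

\begin{defin}
A \emph{presentation} of a projective variety $X$ is a surjective morphism $f\colon Y\to X$ from a toric model. It is \emph{tight} if it is generically finite. It is \emph{$S$-equivariant}, for a subtorus $S\subseteq T$, if the action of $S$ descends to $X$.
\end{defin}

\begin{lemma} \label{lem:quot}
Let $f\colon Y\to X$ be a presentation.
\begin{enumerate}[(a)]
\item There is a quotient map whose fibers have the same connected components as those of $f|_P$. In particular, $\ker(df)$ agrees generically with a standard subbundle.
\item $X$ has a tight presentation.
\item Each irreducible component of a general fiber of $f$ has a presentation.
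\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cL$ be the pullback of an ample line bundle, normalized so that $0$ is a vertex of $\Pi$. Let $T_0$ be the subtorus orthogonal to $\Pi$. Let $A_0$ be the largest abelian subvariety on which $\cL_0\otimes L_m$ is numerically trivial for all vertices $m$. These bundles are semiample, so powers of them descend to $A/A_0$. Thus $(T_0,A_0)$ defines a quotient map $P\to\bar P$.

Every homogeneous section in \eqref{eq:sections} has a power which comes from $\bar P$. For $m$ in the relative interior of $\Pi$, the class $\cL_0\otimes L_m$ comes from an ample class on $A/A_0$. So these powers define a quasi-finite map on $\bar P$, which proves (a).

By Remark~\ref{rmk:subpolytope}, a toric model of $P/T_0$ surjects onto $X$. Its restriction over an abelian subvariety complementary to $A_0$ is a tight presentation, which gives (b). Finally, the inclusion into $P$ of a component of a fiber of $P\to\bar P$ is $T_0$-equivariant, so it extends to a morphism of toric models. This gives (c).
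\end{proof}

\subsection{Results used from the literature}

\begin{thm}[{\cite[Theorem~0.1]{Amb05}}] \label{thm:ambro}
Let $(F,\Delta)$ be a projective klt pair with $K_F+\Delta\sim_\QQ0$. After base change along an \'etale cover $A'$ of its Albanese variety, it is isomorphic over $A'$ to a product $(F_0,\Delta_0)\times A'$ with $F_0$ connected.
\end{thm}

\begin{thm} \label{thm:cited}
Let $X$ be a smooth projective variety of dimension $n$.
\begin{enumerate}[(a)]
\item \textup{(\cite[Theorem~3.1]{Ara06}, \cite[Proposition~2.1]{Hwa07})} Suppose that, for a minimal dominating family of rational curves, the variety of minimal rational tangents at a general point is a finite union of linear spaces of dimension $k-1$. Then there are a $\PP^k$-bundle $\tilde U\to J$ and an \'etale morphism $\tilde U\to X$ which sends general lines in the fibers to members of the family.
\item \textup{(\cite[Theorem~2.2]{Wis91})} The relative dimensions of the contractions of distinct $K_X$-negative extremal rays add up to at most $n$.
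\item \textup{(\cite[Theorem~1.4]{Hor07})} If $X$ is rationally connected and $T_X=\cF\oplus\cG$ with $\cF$ integrable, then the splitting comes from a product decomposition of $X$.
\item \textup{(\cite[Proposition~5.3]{FS09})} If $X$ is toric and every pseudo-effective divisor on $X$ is nef, then $X$ is a product of projective spaces.
\end{enumerate}
\end{thm}

\section{Totally toric valuations} \label{s:val}

In this section $f\colon Y\to X$ is a tight presentation of degree $d$ of a normal variety, and $K=\CC(X)\subseteq L=\CC(P)$.

\subsection{The averaged boundary}

Let $v$ be a valuation of $K$. Extend it to $\bar K$ and compose with the $d$ embeddings of $L$ over $K$. The resulting valuations $v_1,\ldots,v_d$ are the extensions of $v$ to $L$, listed with multiplicity. If $v=w|_K$, we call them the \emph{conjugates} of $w$.

\begin{defin}
The valuation $v$ is \emph{totally toric} if $v_1,\ldots,v_d$ are all toric. We set
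\[
  \cV(f)=\{w\in N_\QQ\mid w|_K\text{ is totally toric}\}.
\]
\end{defin}

The following construction is the usual one for generically finite maps; compare \cite{FG12}.

\begin{lemma} \label{lem:delta}
There is an effective $\QQ$-divisor $\Delta$ on $X$ with $K_X+\Delta\sim_\QQ0$ such that, for every valuation $v$,
\begin{equation} \label{eq:average}
  a(v;X,\Delta)=\frac1d\sum_{j=1}^d a(v_j;Y,D).
\end{equation}
In particular, $(X,\Delta)$ is klt if $\cV(f)=0$.
\end{lemma}

\begin{proof}
Take a non-zero rational top form $\theta$ on $X$, write $f^*\theta=g\,\Omega$, and put $\Delta=\frac1d\dv\Nm(g)-\dv\theta$. For $v=c\ord_E$ let $a_\theta(v)=c(1+\ord_E\theta)$. The Hurwitz formula gives $a_\theta(v)=v_j(g)+a(v_j;Y,D)$ for every $j$. Averaging over $j$ gives \eqref{eq:average}.

If $E$ is a prime divisor on $X$, each extension of $\ord_E$ is $\frac1e\ord_{E'}$ for a prime divisor $E'$ on $Y$. Its log discrepancy is $\frac1e$ or $0$. Hence $\Delta\geq0$.
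\end{proof}

\begin{prop} \label{prop:nef}
If $X$ is $\QQ$-factorial and $\cV(f)=0$, then every pseudo-effective divisor on $X$ is nef. Consequently every big divisor is ample.
\end{prop}

\begin{proof}
It suffices to show that a big divisor $H$ is semiample. Since $(X,\Delta)$ is a klt Calabi--Yau pair, the section ring of $H$ is finitely generated \cite{BCHM}. We may assume that $H$ is Cartier and that this ring is generated in degree one. Let $\mathfrak b$ be the base ideal of $|H|$, and let $\cL=f^*\cO_X(H)$.

Sections of powers of $\cL$ are integral over the section ring of $H$. So for every valuation $u$ of $L$,
\[
  u(\mathfrak b)=\inf\bigl\{\tfrac1k u(\sigma)\ \big|\ 0\neq\sigma\in H^0(Y,\cL^k)\bigr\}.
\]
It is enough to use homogeneous $\sigma$. The divisor of such a section is a combination of the $D_i$ plus a divisor from $A$. Since $\cL$ is big, some non-zero summand in \eqref{eq:sections} belongs to an ample bundle on $A$. Mixing a small multiple of its weight into the weight of $\sigma$ makes the part from $A$ ample, and then that part can be moved off the center of $u$. Hence $u(\mathfrak b)$ depends only on the numbers $u(D_i)$.

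Let $\bar u$ be the toric valuation with $\bar u(D_i)=u(D_i)$ for all $i$. Then $\bar u(\mathfrak b)=u(\mathfrak b)$, and $\bar u\leq u$ on the local ring at the center of $u$. So the integral closure of $\mathfrak b\cO_Y$ is cut out by toric valuations. It is therefore induced from a $T$-invariant ideal on $X(\Sigma)$, and its Rees valuations are toric.

Every extension to $L$ of a Rees valuation of $\mathfrak b$ is a multiple of a Rees valuation of $\mathfrak b\cO_Y$. So the Rees valuations of $\mathfrak b$ are totally toric. By assumption there are none, and $\mathfrak b=\cO_X$.
\end{proof}

\subsection{The Newton polytope of the Jacobian} \label{ss:jac}

For the rest of the section $X$ is smooth. Let $s\in H^0(Y,f^*\omega_X^{-1})$ be the image of $\Omega^{-1}$ under $\det(df)$, and put
\[
  t=f^*\Nm(s)\in H^0(Y,f^*\omega_X^{-d}),\qquad Q=\Newt(s),\qquad Q'=\tfrac1d\Newt(t).
\]
The proof of Lemma~\ref{lem:delta} shows that $d\Delta=\dv\Nm(s)$, and that $w(s)=a(w|_K;X,0)$ for toric $w$. So $s$ vanishes along $D$. It also vanishes wherever $f$ is not \'etale. Thus $f$ is finite \'etale over $X^\circ=X\setminus\operatorname{Supp}\Delta$, and
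\[
  f^{-1}(X^\circ)=\{t\neq0\}\subseteq P .
\]
For $m\in\wt(s)$ consider the rational polyhedral cone
\[
  C_m=\{w\in N_\QQ\mid \pair mw=\min\nolimits_{Q'}w\}.
\]

\begin{lemma} \label{lem:cones}
We have $Q\subseteq Q'$, and $\cV(f)$ is the union of the cones $C_m$. An element $w\in\cV(f)$ lies in $C_m$ if and only if $\pair mw=\min_Qw$.
\end{lemma}

\begin{proof}
By \eqref{eq:order},
\[
  a(w|_K;X,\Delta)=w(s)-\tfrac1d w(t)=\min\nolimits_Qw-\min\nolimits_{Q'}w .
\]
By \eqref{eq:average} this number is non-negative, and it vanishes exactly on $\cV(f)$.
\end{proof}

\begin{lemma} \label{lem:linear}
For each $m\in\wt(s)$ there are linear maps $\gamma_1=\mathrm{id},\gamma_2,\ldots,\gamma_d$ from the span of $C_m$ to $N_\QQ$ such that the conjugates of every $w\in C_m$ are $\gamma_1w,\ldots,\gamma_dw$.
\end{lemma}

\begin{proof}
Choose a vertex $\mu_0$ of $\Newt(t)$ at which all $w\in C_m$ attain their minimum. Choose a small ball $V\subseteq A$ such that, near its closure, $P$ is trivialized and the coefficient $t_{\mu_0}$ has no zeros. For small $\varepsilon>0$, the section $t$ has no zeros on
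\[
  U=V\times\{\tau\in T\mid |\tau^{\mu-\mu_0}|<\varepsilon\text{ for all }\mu\in\wt(t)\setminus\{\mu_0\}\}.
\]
The second factor is logarithmically convex, so $\pi_1(U)=N$. Now $U\times_XY\to U$ is a covering of degree $d$, and its second projection lands in $P$. For a suitable $k>0$, each of the $d$ sheets therefore defines a homomorphism $\gamma_j\colon kN\to\pi_1(P)$. Note that $N=\pi_1(T)$ is a central subgroup of $\pi_1(P)$, because $\pi_2(A)=0$.

Let $w\in C_m\cap kN$, and let $(b,\tau)\in U$ be generic over a countable field of definition of our data. The punctured arc $z\mapsto(b,\tau z^w)$, $0<|z|\leq1$, stays in $U$. On functions defined over that field, the order of vanishing along the arc is $w$. Its $d$ lifts to $U\times_XY$ are arcs in $P$ which compute the conjugates $w_j$ of $w$ in the same way. These conjugates are toric, so the $j$-th lift meets $D_i$ with multiplicity $w_j(D_i)$. Hence its boundary loop represents $w_j\in N\subseteq\pi_1(P)$. This means that $w_j=\gamma_jw$.
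\end{proof}

\begin{prop} \label{prop:dichotomy}
Suppose that $f$ is $S$-equivariant. Then $N_S\subseteq\cV(f)$, and one of the following holds.
\begin{enumerate}[(i)]
\item $\cV(f)=N_{S'}$ for a subtorus $S'$ under which $t$ is semi-invariant.
\item There is $w\in\cV(f)\setminus N_S$ such that no cone $C_m$ contains both $w$ and a conjugate $w'\neq w$.
\end{enumerate}
\end{prop}

\begin{proof}
The sections $s$ and $t$ are $S$-semi-invariant. So the elements of $N_S$ are constant on $Q'$, and they lie in $\cV=\cV(f)$.

Assume that (i) fails. We first construct a non-zero homogeneous function $\ell\colon\cV\to\QQ_{\geq0}$ with three properties: $\ell(w)$ depends only on $w|_K$; $\ell$ vanishes on $N_S$; and $\ell$ is concave and piecewise linear on each $C_m$.

Suppose that some element of $\cV$ is not constant on $Q$. Denoting the conjugates of $w$ by $w_j$, put
\[
  \ell(w)=\sum_{\mu\in\wt(s)}\sum_{j=1}^dw_j(s_\mu/s)=\sum_{\mu\in\wt(s)}w\bigl(f^*\Nm(s_\mu)/t\bigr).
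\]
The terms of the first sum are non-negative, and one of them is positive if $w$ is not constant on $Q$. On $C_m$, the term of the second sum indexed by $\mu$ is the minimum of $w$ on $\Newt(f^*\Nm s_\mu)$ minus $d\pair mw$, which is concave. This term vanishes on $N_S$, because $s_\mu/s$ is $S$-invariant.

Suppose instead that all elements of $\cV$ are constant on $Q$. Then $\cV=C_m$ for every $m$, by Lemma~\ref{lem:cones}. If this cone were a linear subspace, its elements would be constant on $Q'$, and (i) would hold. So there is $\mu\in M$ which is non-negative and not identically zero on $\cV$. Put $\ell(w)=\sum_j\pair{\mu}{w_j}$. This is non-negative, since conjugates of elements of $\cV$ lie in $\cV$. It is linear by Lemma~\ref{lem:linear}, so it vanishes on $N_S$.

Now fix a positive definite quadratic form on $N_\QQ$, and let $\mathsf E(w)=\sum_j|w_j|^2$ for $w\in\cV$. This also depends only on $w|_K$. By Lemma~\ref{lem:linear} it is a positive definite rational quadratic form on each $C_m$. The set $\{\ell\geq1\}$ is a non-empty finite union of rational polyhedra, so $\mathsf E$ attains its minimum on it at a rational point $w$. Clearly $w\notin N_S$.

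Suppose that $w$ and a conjugate $w'\neq w$ lie in one cone $C_m$. They have the same values of $\ell$ and of $\mathsf E$. Their midpoint has $\ell\geq1$ by concavity, and a smaller value of $\mathsf E$ by strict convexity. This contradiction proves (ii).
\end{proof}

\subsection{Descending group actions}

The next two lemmas treat the two cases of Proposition~\ref{prop:dichotomy}.

\begin{lemma} \label{lem:descend}
Let $G$ be a semi-abelian variety acting on $Y$ with finite kernel and preserving $\{t\neq0\}$. Then an isogenous cover of $G$ acts with finite kernel on an \'etale cover $X'$ of $X$. The action can be chosen so that the diagonal action on $Y\times X'$ preserves a component of $Y\times_XX'$.
\end{lemma}

\begin{proof}
Let $W^\circ\to X^\circ$ be the Galois closure of $\{t\neq0\}\to X^\circ$, with group $\Gamma$. Let $W$ be the normalization of $X$ in $\CC(W^\circ)$. After an isogeny, the action of $G$ lifts to the \'etale cover $W^\circ$ of $\{t\neq0\}$. By Blanchard's lemma $G$ acts on the Stein factorization of $f$, so the lifted action extends to $W$.

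Let $\mathbf G$ be the identity component of the group of automorphisms of $W$ which preserve $W^\circ$. It contains the image of $G$ and is normalized by $\Gamma$. Since $W^\circ$ is quasi-finite over $P$, it receives no non-constant map from $\mathbf A^1$. So $\mathbf G$ contains no $\GG_a$, and it is semi-abelian.

We claim that an element $\sigma\in\Gamma$ which fixes a prime divisor $E\subseteq W\setminus W^\circ$ pointwise centralizes $\mathbf G$. The group $\mathbf G$ preserves $E$. Let $\mathbf G_E$ be the kernel of its action on $E$. Then $\sigma$ acts trivially on $\mathbf G/\mathbf G_E$. The identity component of $\mathbf G_E$ has fixed points, so it is a torus. It acts faithfully on the normal line at a general point of $E$, so $\sigma$ commutes with it. Thus $\sigma$ acts unipotently on $\Lie(\mathbf G)$. As $\sigma$ has finite order, the claim follows.

Let $\Gamma'\subseteq\Gamma$ be the centralizer of $\mathbf G$. It is normal, and it contains the inertia groups of all divisors. By purity, $X'=W/\Gamma'$ is \'etale over $X$. The group $\mathbf G$ acts on $X'$, and the required component is the closure of the image of $W^\circ$.
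\end{proof}

\begin{lemma} \label{lem:euler}
Suppose that $f$ is $S$-equivariant, and let $w$ be as in Proposition~\ref{prop:dichotomy}(ii). Then $X$ has a tight presentation which is equivariant for the subtorus generated by $S$ and $w$.
\end{lemma}

\begin{proof}
We may assume that $w\in N$. Put $v=w|_K$, let $w_1,\ldots,w_d$ be the conjugates of $w$, and let $d_0$ be the number of those equal to $w$. Fix an $S$-linearized ample line bundle $H$ on $X$. Let $R\subseteq R_Y$ be the section rings of $H$ and $\cL=f^*H$, and let $\Pi$ be the polytope of $\cL$. Let $\partial$ be the derivation of $R_Y$ which multiplies a section of weight $m$ by $\pair mw$. For a non-zero section $\sigma$ let $\nu(\sigma)=\min_{\wt(\sigma)}w$. In each fixed degree, $\nu$ and the valuation $w$ differ by a constant, by \eqref{eq:order}.

\smallskip
\emph{Step 1: a derivation of $R$.} Let $s'$ be the sum of those $s_m$ for which $\pair mw=\min_Qw$. Then $w(s'/s-1)>0$. By Lemma~\ref{lem:cones} and the choice of $w$, no weight of $s'$ minimizes a conjugate $w_j\neq w$ on $Q$. Hence $w_j(s'/s)>0$ for $w_j\neq w$. For $\sigma\in R_k$ define
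\[
  \eta(\sigma)=\frac1{d_0}\Tr_{L/K}\Bigl(\frac{s'}{s}\,\partial\sigma\Bigr).
\]
Let $E\subseteq Y$ be a prime divisor which lies over a divisor of $X$, with ramification index $e$. If $E\subseteq D$, then $\ord_E(s'/s)\geq0$. Otherwise $\ord_E(s)=e-1$. So $s'/s$ lies in the inverse different in codimension one, and $\eta(\sigma)\in R_k$. Thus $\eta$ is a derivation of $R$. It commutes with $S$, because $s'/s$ is $S$-invariant.

\smallskip
\emph{Step 2: $\eta$ defines a grading.} We have $w_j(\partial\sigma/\sigma)\geq0$ for all $j$, and $w(\partial\sigma/\sigma-\nu(\sigma))>0$. Write the trace as a sum over the $d$ embeddings of $L$. Modulo terms of positive valuation, each of the $d_0$ embeddings which induce $w$ contributes $\nu(\sigma)$ to $d_0\,\eta(\sigma)/\sigma$, and the others contribute nothing. Therefore
\[
  v\bigl(\eta(\sigma)-\nu(\sigma)\sigma\bigr)>v(\sigma).
\]
So $\eta$ preserves the filtration of $R_k$ by $\nu$, and it acts on the $i$-th graded piece as the scalar $i$. Hence $\eta$ is diagonalizable, and an eigenvector $\sigma$ has eigenvalue $\nu(\sigma)$.

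Send each eigenvector $\sigma$ to its initial form, the sum of its components $\sigma_m$ with $\pair mw=\nu(\sigma)$. This defines an injective homomorphism of graded rings $\iota\colon R\to R_Y$. Its image is stable under $S$ and under the one-parameter subgroup $w$.

\smallskip
\emph{Step 3: the new presentation.} By \eqref{eq:order}, the value of $w_j$ on a section of degree $k$ and weight $m$ is a linear form $o_j(m,k)$. Let $o$ be the form attached to $w$, and put
\[
  \Pi'=\{m\in\Pi\mid o(m,1)\leq o_j(m,1)\text{ for all }j\}.
\]
For $\sigma\in R_k$, every weight $m$ of $\sigma$ has $o_j(m,k)\geq v(\sigma)$, and the weights of its initial form have $o(m,k)=v(\sigma)$. So $\iota(R)\subseteq R(\Pi')$.

Conversely, let $\tau\in R(\Pi')$ be homogeneous of degree $k$ and of a single weight, and let $c=w(\tau)$. Then $w_j(\tau)\geq c$ for all $j$. So the characteristic equation
\[
  \tau^d+b_1\tau^{d-1}+\cdots+b_d=0
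\]
has coefficients $b_i\in R_{ik}$ with $v(b_i)\geq ic$. Grade $R_Y$ by $o$. The part of $b_i$ of degree $ic$ is the image under $\iota$ of an $\eta$-component of $b_i$. Taking the part of degree $dc$ of the equation, we find that $\tau$ is integral over $\iota(R)$.

Thus $\iota$ defines a finite surjection $\Proj R(\Pi')\to X$. By Remark~\ref{rmk:subpolytope}, a toric model of $P$ surjects onto $X$. This presentation is tight because $\dim P=\dim X$. It is equivariant by Step~2.
\end{proof}

\subsection{Enlarging the torus}

Let $f$ be $S$-equivariant and let $X'\to X$ be an \'etale cover. A component $Y'$ of $Y\times_XX'$ is a toric model with the same torus. An isogenous cover of $S$ acts on $X'$, compatibly with its action on $Y'$. The kernel of the isogeny acts trivially on $Y'$, hence on $X'$. So $Y'\to X'$ is again an $S$-equivariant tight presentation.

\begin{thm} \label{thm:enlarge}
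Let $f\colon Y\to X$ be an $S$-equivariant tight presentation of a smooth variety. Suppose that $\dim S$ is maximal among all equivariant tight presentations of \'etale covers of $X$. Then $\cV(f)=N_S$.
\end{thm}

\begin{proof}
Case (ii) of Proposition~\ref{prop:dichotomy} is excluded by Lemma~\ref{lem:euler}. In case (i), Lemma~\ref{lem:descend} and the preceding paragraph give an $S'$-equivariant tight presentation of an \'etale cover of $X$. Since $S\subseteq S'$, we get $S'=S$.
\end{proof}

\section{The Fano case} \label{s:fano}

In this section $X$ is smooth of dimension $n>0$ with $\tilde q(X)=0$, and $f\colon Y\to X$ is a tight presentation with $\cV(f)=0$. We keep the notation of \S\ref{ss:jac}.

\subsection{Lifting Frobenius without ordinarity}

\begin{lemma} \label{lem:fano}
The variety $X$ is Fano.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:nef} it suffices to show that $-K_X$ is big. The polytope $Q'$ has full dimension, since a linear form which is constant on it lies in $\cV(f)$.

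For $\mu\in\wt(t)$, let $\Theta_\mu\subseteq A$ be the divisor of the coefficient $t_\mu$. If $\sum\Theta_\mu$ is ample, then every rational point in the interior of $\Newt(t)$ corresponds to an ample class on $A$. In that case $f^*\omega_X^{-1}$ is big by \eqref{eq:sections}.

Otherwise all the $\Theta_\mu$ are pulled back from $A/A_0$, for some abelian subvariety $A_0\neq0$. The monomials in the ratios $t_\mu/t_{\mu'}$ are semi-invariant rational functions on $P$ whose divisors come from $A/A_0$. Their weights form a sublattice $\bar M\subseteq M$ of finite index, and two monomials of the same weight differ by a rational function on $A/A_0$. So they define a quotient map $P\to\bar P$ with $T_0=1$, and the divisor of $t$ on $P$ is pulled back from $\bar P$.

The group $A_0$ acts on $\bar P\times_{A/A_0}A$, and $P$ is an \'etale cover of this variety. So an abelian variety isogenous to $A_0$ acts on $P$. The action commutes with $T$, so it extends to $Y$, and it preserves $\{t\neq0\}$. By Lemma~\ref{lem:descend}, a non-zero abelian variety acts with finite kernel on an \'etale cover $X'$ of $X$. The Nishi--Matsumura theorem then gives $q(X')>0$, a contradiction.
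\end{proof}

Spread out $f$ over a smooth $\ZZ$-algebra contained in $\CC$, which we localize as needed. A \emph{reduction} is a geometric fiber over a closed point. Every reduction of $f$ lifts modulo $p^2$, because the base is smooth.

\begin{lemma} \label{lem:flift}
The reductions of $X$ are $F$-liftable.
\end{lemma}

\begin{proof}
In this proof we use the same letters for the reductions. Let $o_X\in H^1(X,F^*T_X)$ be the obstruction to lifting Frobenius to the given lifting of $X$. Let $o_Y\in H^1(Y,F^*T_Y(-\log D))$ be the logarithmic obstruction class of $(Y,D)$. By functoriality \cite[Variant~3.3.2 and Lemma~3.3.3]{AWZ}, the class $f^*o_X$ is the image of $o_Y$ under $F^*df$.

In characteristic $p$, every class in $H^1(\cO)$ of a projective variety is killed by a finite cover (use Frobenius and Artin--Schreier covers; compare \cite{HH92}). As $F^*T_Y(-\log D)$ is unipotent, the same is true of $o_Y$. Hence $g^*o_X=0$ for some generically finite surjection $g\colon Y'\to X$. By the Leray spectral sequence, $o_X$ maps to zero in $H^1(X,F^*T_X\otimes g_*\cO_{Y'})$.

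The reductions of a Fano manifold are globally $F$-regular \cite[Theorem~1.2]{SS10}. This implies that $\cO_X\to g_*\cO_{Y'}$ splits. Indeed, for some effective divisor $E$ the inclusion $\cO_X\to\cO_X(E)$ factors through $g_*\cO_{Y'}$. Then so does $\cO_X\to F^e_*\cO_X(E)$, and this map splits for $e\gg0$. Thus $o_X=0$.
\end{proof}

On a reduction, a lifting of Frobenius gives a map $\xi\colon F^*\Omega^1_X\to\Omega^1_X$ which is an isomorphism on a dense open set $U_\xi$ \cite[Proposition~3.2.1]{AWZ}. We shall use the following fact from \cite[Lemma~6.2.1]{AWZ} and its proof.

\begin{quote}
$(\ast)$ \ If $c\colon\PP^1\to X$ meets $U_\xi$, then $c$ is free, and $\xi$ induces a Frobenius-linear automorphism of $H^0(\PP^1,c^*\Omega^1_X)$.
\end{quote}

In particular, the image of $H^0(\PP^1,c^*\Omega^1_X)$ in the cotangent space at a point of $U_\xi$ is spanned by $\xi$-fixed vectors. There are only $p^n$ such vectors, so there are only finitely many possibilities for this image.

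\subsection{The Picard rank one case}

\begin{lemma} \label{lem:standard}
Let $Y'\to Y$ be \'etale with $Y'$ connected, and let $Y'\to J$ be a projective surjective morphism. Then the foliation by its fibers agrees generically with the pullback of a standard subbundle.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a component of a very general fiber. It is smooth, projective and transversal to the strata of $D$, and its normal bundle is trivial. So $\cT=T_\Lambda(-\log D|_\Lambda)$ is a unipotent subbundle of $T_Y(-\log D)|_\Lambda$. The kernel and the image of $\cT\to\Lie(A)\otimes\cO_\Lambda$ are therefore constant. It follows that $\Lambda$ maps onto a coset of an abelian subvariety $A_0$, and that the components of the general fibers of this map are, inside $P$, cosets of a subtorus $T_0$.

If $D_i$ meets $\Lambda$, then $\cT$ contains the Euler field of $D_i$ along the intersection, so $u_i\in N_{T_0}$. Hence, for $m\in M\cap N_{T_0}^\perp$, the tautological trivialization of $L_m$ over $P$ extends to a trivialization over all of $\Lambda$. So $L_m$ is torsion on the coset of $A_0$.

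There are only countably many possibilities for $A_0$, for $T_0$ and for the orders of torsion. So we may assume that they are constant on a dense set of $\Lambda$. By the seesaw theorem, $(T_0,A_0)$ defines a quotient map. This map contracts the $\Lambda$, because they are complete. Its fibers have dimension $\dim\Lambda$, and the lemma follows.
\end{proof}

\begin{prop} \label{prop:rankone}
If $\rho(X)=1$, then $X\isom\PP^n$.
\end{prop}

\begin{proof}
Fix a minimal dominating family of rational curves. A general member $c$ satisfies
\[
  c^*T_X\isom\cO(2)\oplus\cO(1)^{k-1}\oplus\cO^{n-k},
\]
and the variety of minimal rational tangents at a general point $x$ has dimension $k-1$ (see \cite[IV.2]{Kol96}, \cite{Ara06}). The ample part of $c^*T_X$ is the annihilator of $H^0(c^*\Omega^1_X)$. It defines a $k$-dimensional subspace of $T_xX$ which contains the tangent direction of $c$.

On a reduction, $(\ast)$ shows that only finitely many such subspaces occur at a general point. This is a statement about the dimension of the image of a morphism to a Grassmann bundle, so it holds over $\CC$ too. Hence the variety of minimal rational tangents is a finite union of linear spaces. Theorem~\ref{thm:cited}(a) gives a $\PP^k$-bundle $\tilde U\to J$ with $\tilde U$ \'etale over $X$. If $k=n$ we are done, since $X$ is simply connected. Assume that $k<n$.

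Let $K'/K$ be a finite Galois extension containing $L$ and $\CC(\tilde U)$, with group $\Gamma$. Let $\cG\subseteq\operatorname{Der}(K')$ be the foliation defined by $\tilde U\to J$. We apply Lemma~\ref{lem:standard} to the components of $\tilde U\times_XY$. It shows that for each $\sigma\in\Gamma$, the foliation $\sigma\cG$ is the pullback of a standard subbundle $\cF_\sigma\subseteq T_Y(-\log D)$.

We claim that $\sigma\cG=\cG$ for all $\sigma$. Since $X$ is smooth and simply connected, $\Gamma$ is generated by inertia groups of divisors. So let $\sigma$ lie in the inertia group of a valuation $u$ of $K'$ over a prime divisor of $X$. If $u$ is trivial on $\CC(J)$, then it has a center on $\tilde U$, because $\tilde U\to J$ is proper. As $\tilde U\to X$ is \'etale, $\sigma$ then fixes $\CC(\tilde U)$ pointwise, so it preserves $\cG$.

Suppose that $u$ is non-trivial on $\CC(J)$. Its restriction to $L$ is given by a prime divisor $E$ on $Y$. If $E\not\subseteq D$, then $E$ does not dominate the target of the quotient map which defines $\cF_1$, so $\cF_1$ is tangent to $E$. The same holds for $\cF_\sigma$, since $\sigma$ fixes $u$. Thus, whether or not $E\subseteq D$, both $\cF_1$ and $\cF_\sigma$ are subbundles of $T_Y(-\log E)$ at the generic point of $E$.

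This bundle pulls back to the module of logarithmic derivations of the valuation ring of $u$, and $\sigma$ acts trivially on the closed fiber of that module. So $\cF_1$ and $\cF_\sigma$ have the same fiber at a general point of $E$. Being standard, they are equal. This proves the claim.

It follows that $\cG$ descends to a foliation on $X$. Its conormal sheaf is trivial along a general minimal curve. As $\rho(X)=1$ and $X$ is Fano, the determinant of this sheaf is trivial. This yields a non-zero section of $\Omega_X^{n-k}$, which is impossible on a Fano manifold.
\end{proof}

\subsection{Higher Picard rank}

\begin{prop} \label{prop:product}
If $\rho(X)\geq2$, then $X$ is a product of two varieties of positive dimension.
\end{prop}

\begin{proof}
Let $\phi_1,\ldots,\phi_r$ be the contractions of all the extremal rays, so that $r\geq2$. By Proposition~\ref{prop:nef} they are of fiber type. Let $\cF_i\subseteq T_X$ be the foliation defined by $\phi_i$, and let $\cN_i\subseteq\Omega^1_X$ be its conormal sheaf. Let $C_i$ be a general very free rational curve in a general fiber of $\phi_i$. Then $\cN_i|_{C_i}$ is the trivial subbundle generated by $H^0(\Omega^1_X|_{C_i})$.

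Put $\cN=\bigcap\cN_i$. Pass to a reduction, and choose the $C_i$ there so that they meet $U_\xi$. By $(\ast)$, the map $\xi$ preserves each $\cN_i$, so it preserves $\cN$. Moreover $\xi\colon F^*\cN_i\to\cN_i$ is an isomorphism along $C_i$. So $F^*\cN\to\cN$ is injective on every fiber along $C_i$, and hence it is an isomorphism there. This forces $\deg\cN|_{C_i}=0$ for all $i$.

Over $\CC$ we conclude that $\det\cN$ is trivial. A Fano manifold has no holomorphic forms of positive degree, so $\cN=0$. Therefore $\bigoplus\cF_i\to T_X$ is generically surjective. By Theorem~\ref{thm:cited}(b) it is generically an isomorphism. Its determinant vanishes on an effective divisor $E$ with
\[
  -K_X\sim E+\sum_j c_1(\cF_j).
\]
By Lemma~\ref{lem:quot}(a), applied to $\phi_j\circ f$, a standard subbundle maps generically isomorphically to $f^*\cF_j$. Taking determinants and norms, we see that a multiple of $c_1(\cF_j)$ is effective. So $c_1(\cF_j)$ is nef, by Proposition~\ref{prop:nef}.

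Since $-K_X\cdot C_i=c_1(\cF_i)\cdot C_i$, we get $E\cdot C_i\leq0$ for all $i$. The $C_i$ generate the cone of curves, so $E=0$. The $\cF_i$ are reflexive, hence $T_X=\bigoplus\cF_i$. We conclude by Theorem~\ref{thm:cited}(c).
\end{proof}

\section{Proof of the main theorem} \label{s:proof}

\subsection{The quotient by the torus} \label{ss:git}

Let $X$ be smooth, and let $f\colon Y\to X$ be an $S$-equivariant tight presentation with $\cV(f)=N_S$. Let $\bar S$ be the image of $S$ in $\Aut(X)$. Fix a linearized ample line bundle $H$ and a vertex of its weight polytope, and let $Z\subseteq X$ be the corresponding component of the fixed locus. By \cite{BB73}, $Z$ is smooth, and an open subset of $X$ is a Zariski-locally trivial bundle over $Z$ whose fiber is a representation of $\bar S$.

Shift the linearization to a general rational point in the interior of the weight polytope, close to the chosen vertex. Then all semistable points are stable, and the stable locus $X^{\rm s}$ lies in the bundle above. The quotient
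\[
  F=X^{\rm s}/\bar S
\]
is projective with finite quotient singularities. It comes with a Zariski-locally trivial fibration $\phi\colon F\to Z$ whose fibers are projective toric varieties. In particular
\begin{equation} \label{eq:pi1}
  \pi_1(X)\isom\pi_1(Z)\isom\pi_1(F).
\end{equation}
Let $B=\sum(1-\frac1{k_i})B_i$ be the branch divisor of the quotient, where $k_i$ is the order of the generic stabilizer over the prime divisor $B_i\subseteq F$. The pair $(F,B)$ is klt and locally trivial over $Z$. If $S=1$, then $F=Z=X$ and $B=0$.

\begin{lemma} \label{lem:git}
In this situation the following hold.
\begin{enumerate}[(a)]
\item The valuation of a prime divisor contained in $X\setminus X^{\rm s}$ is trivial on $\CC(F)$.
\item There is a klt pair $(F,\Delta_F)$ with $K_F+\Delta_F\sim_\QQ0$ and $\Delta_F\geq B$. Every pseudo-effective divisor on $F$ is nef.
\item The divisor $\phi^*K_Z-K_F-B$ is nef.
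\end{enumerate}
\end{lemma}

\begin{proof}
The $S$-invariants in the section ring of $f^*H$, for the shifted linearization, form the ring $R(\Pi')$ of a slice $\Pi'$ of $\Pi$. This ring is finite over the homogeneous coordinate ring of $F$, and its sections have no common zero on $P$. So $f(P)\subseteq X^{\rm s}$. By Remark~\ref{rmk:subpolytope} we also get a tight presentation $\bar f\colon\bar Y\to F$, where $\bar Y$ is a toric model of $P/S$.

(a) The preimage of such a divisor lies in $D$, so its valuation is totally toric. It therefore comes from $N_S$, and it is trivial on $S$-invariant functions.

(b) Let $\bar w\in\cV(\bar f)$, and lift it to $w\in N_\QQ$. The connected group $S$ permutes the conjugates of $w$, so it fixes each of them. Their restrictions to $\CC(P/S)$ are conjugates of $\bar w$, and so they are toric. By Lemma~\ref{lem:invariant} we get $w\in\cV(f)=N_S$, that is, $\bar w=0$. Thus $\cV(\bar f)=0$, and Lemma~\ref{lem:delta} and Proposition~\ref{prop:nef} apply to $F$.

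The pullback of $B_i$ to $X^{\rm s}$ is divisible by $k_i$. So every divisor of $P/S$ over $B_i$ has ramification index divisible by $k_i$. By \eqref{eq:average} this gives $\Delta_F\geq B$.

(c) The stack $[X^{\rm s}/\bar S]$ is smooth and proper over $Z$, and its relative canonical bundle is the pullback of $K_F+B-\phi^*K_Z$. Let $\cF$ be the standard subbundle attached to $\phi\circ\bar f$ by Lemma~\ref{lem:quot}(a). The map $P/S\to[X^{\rm s}/\bar S]$ pulls back relative top forms to sections of $\det\cF^\vee\isom\cO$, and it does so generically isomorphically.

These sections are also regular along the boundary of $\bar Y$. Indeed, the map to the stack extends over the generic point of a boundary divisor after extracting a root of its equation, and this does not change the logarithmic tangent bundle. So a multiple of $\bar f^*(\phi^*K_Z-K_F-B)$ is effective, and we conclude by (b).
\end{proof}

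\begin{lemma} \label{lem:assemble}
Suppose that $F\isom F_1\times A_1$, where $A_1$ is an abelian variety and $F_1$ is a toric variety with open torus $T_1$. Suppose also that $B$ does not meet $T_1\times A_1$. Then $X$ is a toric fibration over $A_1$.
\end{lemma}

\begin{proof}
Let $P_X\subseteq X^{\rm s}$ be the preimage of $T_1\times A_1$. At a point of $P_X$ the stabilizer acts faithfully on a slice, without reflections and with smooth quotient. So it is trivial. Thus $P_X$ is an $\bar S$-torsor over $T_1\times A_1$. Line bundles on $T_1\times A_1$ come from $A_1$, so $P_X=\Spec_{A_1}\bigoplus L'_m$ is a torus bundle over $A_1$ with torus $\bar S\times T_1$. The projection extends to a morphism $\alpha\colon X\to A_1$, since $X$ is smooth.

Let $E_1,\ldots,E_r$ be the prime divisors in $X\setminus P_X$. Each $\ord_{E_i}$ is $\bar S$-invariant. If $E_i$ meets $X^{\rm s}$, it lies over a boundary divisor of $F_1\times A_1$. If not, Lemma~\ref{lem:git}(a) applies. In both cases $\ord_{E_i}$ is a toric valuation of $P_X$, by Lemma~\ref{lem:invariant}.

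Write $H=\alpha^*H_0\otimes\cO_X(\sum a_iE_i)$. It follows that
\[
  \alpha_*H^k=\bigoplus_{m\in k\Pi_X}H_0^k\otimes L'_m
\]
for a rational polytope $\Pi_X$. So $X=\Proj_{A_1}\bigoplus\alpha_*H^k$ is the toric fibration associated with $P_X$ and the normal fan of $\Pi_X$.
\end{proof}

\subsection{The induction}

\begin{thm} \label{thm:main}
Let $X$ be a smooth projective variety which is the image of a proper toric fibration over an abelian variety. Then an \'etale cover of $X$ is a toric fibration over an abelian variety. If $\tilde q(X)=0$, then $X$ is toric.
\end{thm}

\begin{proof}
The second assertion follows from the first. Indeed, the cover is then toric, so $X$ is rationally connected, and hence simply connected.

We prove the first assertion by induction on $n=\dim X$, the case $n=0$ being trivial. By Lemma~\ref{lem:quot}(b), every \'etale cover of $X$ has a tight presentation. In particular $\tilde q(X)\leq n$. We pass to a cover which has an $S$-equivariant tight presentation $f$ with $\dim S$ as large as possible, and then to a further cover with $q(X)=\tilde q(X)$. Both properties persist on further covers. By Theorem~\ref{thm:enlarge} we have $\cV(f)=N_S$, so \S\ref{ss:git} applies.

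\smallskip
\emph{Case 1: $q(X)>0$.} By Lemma~\ref{lem:git}(b) and Theorem~\ref{thm:ambro}, we may assume that
\[
  (F,\Delta_F)\isom(F_1,\Delta_1)\times A_1,
\]
where $A_1$ is the Albanese variety of $X$. Since $B\leq\Delta_F$, the divisor $B$ is pulled back from $F_1$.

Let $X_1$ be a general fiber of $X\to A_1$. It is smooth and connected, of dimension less than $n$, and it has a presentation by Lemma~\ref{lem:quot}(c). Its quotient by $\bar S$ is $F_1$. Applying \eqref{eq:pi1} to $X$ and to $X_1$, we get $\pi_1(X)\isom\pi_1(X_1)\times\pi_1(A_1)$. Hence $\tilde q(X_1)=0$, and $X_1$ is toric by induction.

The torus $\bar S$ lies in a maximal torus of $\Aut(X_1)$. All maximal tori are conjugate, so this one has a dense orbit. It makes $F_1$ a toric variety, and it preserves the branch divisor. So Lemma~\ref{lem:assemble} applies.

\smallskip
\emph{Case 2: $q(X)=0$ and $S\neq1$.} Now $\dim Z<n$ and $\tilde q(Z)=0$, and $Z$ has a presentation because $F$ does. So $Z$ is toric by induction. Pseudo-effective divisors on $Z$ are nef by Lemma~\ref{lem:git}(b). By Theorem~\ref{thm:cited}(d), $Z$ is a product of projective spaces.

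The divisor $\Xi=\phi^*K_Z-K_F-B$ is nef by Lemma~\ref{lem:git}(c), and it is big on the toric fibers of $\phi$. Hence $-(K_F+B)=\Xi-\phi^*K_Z$ is big, and therefore ample. So $\Xi$ is $\phi$-ample, and it is semiample by the base point free theorem.

Choose a finite surjection $A'\to Z$ from an abelian variety, for instance from a product of elliptic curves. Let $(F',B')$ be the base change of $(F,B)$. It is a klt pair with Albanese variety $A'$, and $-(K_{F'}+B')$ is the pullback of $\Xi$. Adding a general effective $\QQ$-divisor in this semiample class, we obtain a klt Calabi--Yau pair. By Theorem~\ref{thm:ambro} we may assume that $(F',B')\isom(F_0,B_0)\times A'$, where $(F_0,B_0)$ is a fiber of $\phi$.

For divisible $k$, the bundles $\phi_*\cO_F(k\Xi)$ thus become trivial on $A'$. So they are numerically flat, and hence trivial, because $Z$ is a product of projective spaces. Their sum is then a constant sheaf of algebras, and $F\isom F_0\times Z$. This trivialization pulls back to that of $F'$, up to an automorphism of $F_0$. So $B=B_0\times Z$. Now $F$ is toric and $B$ lies in its boundary, and Lemma~\ref{lem:assemble} applies with $A_1=0$.

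\smallskip
\emph{Case 3: $q(X)=0$ and $S=1$.} This is the situation of Section~\ref{s:fano}. If $\rho(X)=1$, then $X\isom\PP^n$ by Proposition~\ref{prop:rankone}. Otherwise $X$ is a non-trivial product by Proposition~\ref{prop:product}. Both factors are Fano and have presentations, so they are toric by induction.
\end{proof}

\begin{remark} \label{rmk:dhp}
Suppose that $X$ is the image of an abelian variety. Then $X$ has a tight presentation with $T=1$, so that $\cV(f)=0$. By Lemma~\ref{lem:delta} and Theorem~\ref{thm:ambro}, an \'etale cover of $X$ is a product $X_1\times A_1$ with $\tilde q(X_1)=0$. The factor $X_1$ is toric by Theorem~\ref{thm:main}. It is a product of projective spaces by Proposition~\ref{prop:nef} and Theorem~\ref{thm:cited}(d). This is the projective case of \cite{DHP08}.
\end{remark}

\section{Positive characteristic} \label{s:charp}

\subsection{A surface on which a power of Frobenius lifts}

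Quotients by $\ZZ/p$ which are not $F$-liftable appear in \cite[Remark~3.1.7]{AWZ}. The following is a supersingular counterpart, which no \'etale cover simplifies.

Let $E$ be an elliptic curve over $\FF_p$ whose Frobenius has trace zero. It is supersingular, and $F_E^4=[p^2]$. Let $\tilde E$ be a lifting of $E$ to $\ZZ/p^2$. Let $\tilde V$ be the extension of $\cO_{\tilde E}$ by itself given by a generator of $H^1(\tilde E,\cO_{\tilde E})$, and put $\tilde X=\PP(\tilde V)$. We denote the reductions modulo $p$ by $V$ and $X$, and the projections by $\mathrm{pr}$.

\begin{thm} \label{thm:charp}
There is a finite surjection $g\colon\tilde E\times\PP^1\to\tilde X$, and $F_X^4$ lifts to $\tilde X$. No \'etale cover of $X_{\bar\FF_p}$ is a toric fibration over its Albanese variety.
\end{thm}

\begin{proof}
The map $[p^2]$ acts on $H^1(\tilde E,\cO_{\tilde E})$ as multiplication by $p^2=0$. So the base change of $\tilde X$ along $[p^2]$ is $\tilde E\times\PP^1$. This defines $g$.

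Since $F_X^4$ covers $[p^2]$, we have $F_X^4=g\circ(\mathrm{pr},u)$ modulo $p$, for some morphism $u\colon X\to\PP^1$. As $E$ is supersingular, $F_E^*V$ is trivial. So $F_X^3$ factors in the same way through a trivial $\PP^1$-bundle. Two trivializations of a $\PP^1$-bundle over $E$ differ by a constant automorphism, and it follows that $u=u'\circ F_X=F_{\PP^1}\circ u'$ for some $u'\colon X\to\PP^1$.

Lift $u'$ locally to $\tilde X$, and compose with the map $x\mapsto x^p$ of $\PP^1_{\ZZ/p^2}$. The differential of this map vanishes modulo $p$, so the composite does not depend on the local lifting. We obtain a global lifting $\tilde u$ of $u$, and $g\circ(\mathrm{pr},\tilde u)$ lifts $F_X^4$.

Over $\bar\FF_p$, every \'etale cover of $X$ is the base change along an isogeny of degree prime to $p$. The pullback of $V$ along such an isogeny is still a non-split extension, so it is indecomposable. If the cover were a toric fibration over its Albanese variety, then after a further isogeny splitting the torus it would have two disjoint sections. The pullback of $V$ would then be a sum of line bundles, a contradiction.
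\end{proof}

\end{document}
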